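\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
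\newcommand{\rank}{\operatorname{rank}}
\newcommand{\charac}{\operatorname{char}}
\newcommand{\eHK}{e_{\mathrm{HK}}}

\begin{document}

\title[Equidimensional invariant subrings]
{Popov's conjecture on equidimensional invariant subrings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A50, 13A35; Secondary 14L24, 14E30.}
\keywords{Invariant subrings, cofree representations, Popov's conjecture,
$F$-signature, Hilbert--Kunz multiplicity}

\begin{abstract}
A polynomial ring which is free over an invariant subring has an
equidimensional quotient map. In 1976, V.~L.~Popov conjectured the converse for
connected semisimple groups in characteristic zero. We prove this conjecture
for all connected reductive groups. The proof uses no classification: it rests
on the limit of torus characters of Frobenius powers. The same idea shows that
the $F$-signature of the base of an equidimensional projective morphism with
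smooth source becomes an integer when multiplied by the Euler characteristic of
any coherent sheaf on the generic fiber. It follows that, in characteristic
zero, such a morphism onto a normal variety is flat and has smooth base if its
general fiber is rationally connected.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field, $G$ a reductive group over $k$, and
$V$ an $n$-dimensional representation of $G$. We write
$S=k[V]=k[x_1,\dots,x_n]$ for the coordinate ring of $V$ and $R=S^G$ for its
invariant subring. Let $\fkm$ be the homogeneous maximal ideal of $R$, and put
$d=\dim R$. For a finite-dimensional representation $W$, the $R$-module
$M(W)=(S\otimes_kW)^G$ is called a module of covariants. In characteristic
$p>0$, the letter $q$ always stands for a power $p^e$.

When $G$ is finite of order prime to $p$, the $R$-module $R^{1/q}$ is a direct
sum of modules of covariants \cite{SVdB}. M.~Hashimoto and Y.~Nakajima found the
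asymptotic multiplicities in this decomposition.

\begin{thm}[{\cite[Theorem~3.4]{HN}}]\label{HN}
Let $G\subset\GL(V)$ be a finite group of order prime to $p=\charac k>0$ without
pseudo-reflections, and let $W$ be irreducible. Then the multiplicity of $M(W)$
in $R^{1/q}$, divided by $q^d$, tends to $\dim_kW/|G|$.
\end{thm}

For $W=k$ this limit is the $F$-signature $s(R)$ of \cite{HL}, and the formula
$s(R)=1/|G|$ is due to K.-i.~Watanabe and K.~Yoshida \cite{WY2}. The proof in
\cite{HN} takes the limit of the characters of $S/(x_1^q,\dots,x_n^q)$. The
theorem has been extended to modular representations \cite{HS} and to finite
group schemes \cite{HK}. For connected groups the picture is different, since
the summands of $R^{1/q}$ need not be modules of covariants \cite{RSV}. We will
see that a limit of characters still gives strong information about connected
groups, under the first of the following two conditions.

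\begin{dfn}
The representation $V$ is equidimensional if $\dim S/\fkm S=n-d$, or
equivalently, if all fibers of $\Spec S\to\Spec R$ have dimension $n-d$. It is
cofree if $S$ is a free $R$-module.
\end{dfn}

It is well known that $V$ is cofree if and only if it is equidimensional and $R$
is a polynomial ring. Every representation of a finite group is equidimensional,
and most of them are not cofree. For connected groups the two conditions have
been expected to agree.

\begin{conj}[{\cite{Pop}, see also \cite[\S8]{PV}}]\label{popov}
If $\charac k=0$ and $G$ is connected, then every equidimensional representation
of $G$ is cofree.
\end{conj}

V.~L.~Popov stated this for semisimple groups, and it is also known as the
Russian conjecture. It has been verified in several cases.

\begin{thm}
Conjecture~\ref{popov} holds if one of the following conditions is satisfied.
\begin{enumerate}
\item $G$ is simple \textup{(\cite{Pop}} for irreducible $V$,
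      \textup{\cite{Sch}} in general\textup{)}.
\item $G$ is semisimple and $V$ is irreducible \textup{\cite{Lit}}.
\item $G$ is semisimple with two simple factors \textup{\cite{Weh2}}.
\item $G$ is a torus \textup{\cite{Weh1}}.
\item $G$ is semisimple and $d=2$ \textup{\cite{Kem}}.
\end{enumerate}
\end{thm}

\begin{rem}
The cases (1)--(3) were obtained by classifying the equidimensional
representations. As far as we know, the general case has remained open.
\end{rem}

Our main result is that Conjecture~\ref{popov} is true (Theorem~\ref{main}). We
have to show that $\Tor_1^R(k,S)=0$. In characteristic zero this module has no
non-zero $G$-invariants, because $\Tor_1^R(k,S)^G=\Tor_1^R(k,R)$. Two questions
then lead to the results of this paper.
\begin{itemize}
\item Does equidimensionality force a maximal torus of $G$ to act trivially on
      the lowest degree part of $\Tor_1^R(k,S)$?
\item What does equidimensionality force when the quotient map is replaced by a
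      projective morphism?
\end{itemize}

In Section~\ref{sec:char}, we answer the first question affirmatively by using
the Frobenius map. In Section~\ref{sec:main}, we deduce the conjecture. In
Section~\ref{sec:proj}, we answer the second question by an integrality theorem
for the $F$-signature (Theorem~\ref{integral}). As a consequence, an
equidimensional Mori contraction of a smooth variety in characteristic zero is
flat and has smooth base (Corollary~\ref{mori}).

\section{Characters of Tor modules}\label{sec:char}

In this section only a torus is involved, and $k$ may be any field. We grade
$S=k[x_1,\dots,x_n]$ by $\ZZ\times\ZZ^r$, giving $x_j$ the bidegree
$(1,\lambda_j)$. The two components of a bidegree are called the degree and the
weight. Let $R\subset S$ be any finitely generated graded subalgebra whose
elements have weight $0$, and let $\fkm=R_{>0}$. We assume that
\begin{equation}\label{equi}
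\dim R+\dim S/\fkm S\le n.
\end{equation}
Graded $R$-modules are regarded as having weight $0$.

\begin{dfn}
Let $N$ be a bigraded vector space whose degrees are bounded below and which is
finite-dimensional in each degree. Its character is
\[
H(N;t,u)=\sum_{i,\lambda}(\dim_kN_{i,\lambda})\,t^iu^\lambda,
\qquad u=(u_1,\dots,u_r),
\]
and its Hilbert series is $H(N;t)=H(N;t,1)$. If $N$ is a finitely generated
bigraded $S$-module, we put $K(N;t,u)=H(N;t,u)/H(S;t,u)$.
\end{dfn}

The series $K(N;t,u)$ is a Laurent polynomial. Indeed, it is the alternating sum
of the monomials $t^iu^\lambda$ given by the bidegrees of the basis elements in
a finite bigraded free resolution of $N$. The main theorem depends on the
following fact.

\begin{prop}\label{key}
For every finitely generated graded $R$-module $M$, the Laurent polynomial
$K(M\otimes_RS;t,u)$ does not depend on $u$.
\end{prop}

\begin{rem}
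This is obvious if $S$ is flat over $R$, and the point is that \eqref{equi}
suffices. The limit \eqref{limit} in the proof is a normalized form of the
Frobenius--Poincar\'e function of A.~Mukhopadhyay \cite{Muk}, which is closely
related to the density function of V.~Trivedi \cite{Tri}. The comparison with a
free submodule goes back to P.~Monsky \cite{Mon}, in the case of finitely
generated modules.
\end{rem}

We first show that $S$ is free over $R$ up to an error of smaller growth. The
filtration used here is familiar from proofs of generic freeness.

\begin{lem}\label{almostfree}
There is a free $R$-submodule $L\subset S$ with a basis consisting of monomials
such that $H(S/L;t)=O\bigl((1-t)^{-(n-1)}\bigr)$ as $t\to1^-$.
\end{lem}

\begin{proof}
We use the degree lexicographic order. For a monomial $w$, consider the
homogeneous ideal
\[
\fka_w=\Bigl\{a\in R\Bigm| aw\in\sum_{w'<w}Rw'\Bigr\}.
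\]
If $w$ divides $w''$, then $\fka_w\subset\fka_{w''}$. Hence the monomials with
$\fka_w\neq0$ are the multiples of finitely many of them. Since $R$ is a domain,
there is a homogeneous element $c\ne0$ of $R$ which lies in every non-zero
$\fka_w$.

The monomials with $\fka_w=0$ are linearly independent over $R$, as one sees by
looking at the largest monomial in a relation. Let $L$ be their $R$-span. The
submodules $\sum_{w'\le w}Rw'$ form an exhaustive filtration of $S$ with factors
$(R/\fka_w)(-\deg w)$. Therefore
\[
H(S/L;t)=H(S;t)-H(L;t)=\sum_{\fka_w\ne0}t^{\deg w}H(R/\fka_w;t).
\]

Suppose that $w$ is the leading monomial of a homogeneous element of $\fkm S$.
That element is an $R$-linear combination of monomials of degree less than
$\deg w$. So $\fka_w=R$, and $w$ contributes nothing to the sum. The remaining
monomials form a $k$-basis of $S/\fkm S$. Thus, coefficientwise,
\[
H(S/L;t)\le H(S/\fkm S;t)\,H(R/cR;t).
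\]
By \eqref{equi}, the right-hand side has a pole of order at most $n-1$ at $t=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Choose a presentation $E'\xrightarrow{\varphi}E\to M\to0$ by finitely generated
graded free $R$-modules, and put $K(t,u)=K(M\otimes_RS;t,u)$.

(i) Suppose that $\charac k=p>0$. Let $\varphi_q:E'_q\to E_q$ be obtained from
$\varphi$ by raising the entries of its matrix to the $q$-th power and
multiplying the degrees of the basis elements by $q$. Put
$M_q=\Coker\varphi_q$. The Frobenius map of $S$ is flat, so the same operation
turns a bigraded free resolution of $M\otimes_RS$ into one of $M_q\otimes_RS$,
with all bidegrees multiplied by $q$. Hence
\begin{equation}\label{frob}
H(M_q\otimes_RS;t,u)=K(t^q,u^q)\,H(S;t,u).
\end{equation}

Fix $t\in(0,1)$ and $u\in\RR_{>0}^r$ such that
$\theta=\max_jtu^{\lambda_j}<1$. For a bigraded vector space $N$, we abbreviate
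\[
|N|_q=H(N;t^{1/q},u^{1/q}).
\]
This is a sum of non-negative real numbers, and it is additive on short exact
sequences. We have
\[
|S|_q=\prod_{j=1}^n\frac1{1-(tu^{\lambda_j})^{1/q}}\sim Cq^n\qquad(q\to\infty)
\]
for some $C>0$. Every bidegree $(i,\lambda)$ occurring in $S$ satisfies
$t^iu^\lambda\le\theta^i$. So for $L$ as in Lemma~\ref{almostfree},
\[
|S/L|_q\le H(S/L;\theta^{1/q})=O(q^{n-1}).
\]
Raising all degrees by $qa$ multiplies $|\cdot|_q$ by the constant $t^a$. Thus
$|E_q\otimes_R(S/L)|_q$ and $|E'_q\otimes_R(S/L)|_q$ are also $O(q^{n-1})$.

Let $I_q\subset E_q\otimes_RS$ be the image of $E'_q\otimes_RS$, and let
$I'_q\subset I_q$ be the image of $E'_q\otimes_RL$. Then $I_q/I'_q$ is a
quotient of $E'_q\otimes_R(S/L)$, and so
\begin{align*}
|M_q\otimes_RS|_q&=|E_q\otimes_RS|_q-|I_q|_q\\
&=|E_q\otimes_RL|_q-|I'_q|_q+O(q^{n-1})
 =|M_q\otimes_RL|_q+O(q^{n-1}).
\end{align*}
Since $L$ has a bihomogeneous basis and $R$ and $M_q$ have weight $0$,
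\[
|M_q\otimes_RL|_q=\rho_q(t)\,|L|_q,\qquad\text{where}\quad
\rho_q(t)=\frac{H(M_q;t^{1/q})}{H(R;t^{1/q})}.
\]
If $E=\bigoplus_iR(-a_i)$, then $0\le\rho_q(t)\le\sum_it^{a_i}$ for all $q$.
Combining these facts with \eqref{frob}, we obtain
\[
K(t,u)\,|S|_q=|M_q\otimes_RS|_q=\rho_q(t)\,|S|_q+O(q^{n-1}),
\]
and therefore
\begin{equation}\label{limit}
K(t,u)=\lim_{q\to\infty}\rho_q(t).
\end{equation}
The right-hand side does not involve $u$. So the Laurent polynomials $K(t,u)$
and $K(t,1)$ agree on a non-empty open subset of $\RR^{1+r}$, and they are
equal.

(ii) Suppose that $\charac k=0$, and put $d=\dim R$. Choose homogeneous algebra
generators $f_1,\dots,f_s\in\fkm$ of $R$ such that $R$ is integral over
$k[f_1,\dots,f_d]$. Fix an equation of integral dependence for each $f_i$, and
write the entries of $\varphi$ as polynomials in the $f_i$. Let $A\subset k$ be
a finitely generated subring containing the coefficients of the $f_i$ and of all
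these expressions, and put $S_A=A[x_1,\dots,x_n]$. By generic freeness, after
inverting an element of $A$ we may assume that $S_A/(f_1,\dots,f_s)$ and the
cokernel of the matrix $\varphi$ over $S_A$ are free over $A$. Their bigraded
components are then projective $A$-modules of finite rank.

Let $\kappa$ be the residue field of a maximal ideal of $A$. It is a finite
field. Let $R_\kappa\subset S_\kappa=\kappa[x_1,\dots,x_n]$ be the subalgebra
generated by the images of the $f_i$, and let $M_\kappa$ be the cokernel of
$\varphi$ over $R_\kappa$. Then $\dim R_\kappa\le d$, and
$S_\kappa/(f_1,\dots,f_s)$ has the same Hilbert series as $S/\fkm S$. So
\eqref{equi} holds over $\kappa$. Since $M_\kappa\otimes_{R_\kappa}S_\kappa$ has
the same character as $M\otimes_RS$, the assertion follows from (i).
\end{proof}

\begin{cor}\label{lowest}
If $i\ge1$ and $\Tor_i^R(k,S)\ne0$, then the non-zero component of
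$\Tor_i^R(k,S)$ of lowest degree is concentrated in weight $0$.
\end{cor}

\begin{proof}
Let $E_\bullet$ be the minimal graded free resolution of $k$ over $R$, and put
$M_i=\Coker(E_{i+1}\to E_i)$. There is an exact sequence
\[
0\to\Tor_i^R(k,S)\to M_i\otimes_RS\to E_{i-1}\otimes_RS\to
M_{i-1}\otimes_RS\to0 .
\]
By Proposition~\ref{key}, the character of $\Tor_i^R(k,S)$ equals
$P(t)H(S;t,u)$ for a Laurent polynomial $P$ in $t$ alone. Since the degree zero
part of $S$ is $k$, the term of lowest degree in this product is that of $P(t)$.
\end{proof}

The assumption \eqref{equi} cannot be omitted.

\begin{ex}
Give the variables of $S=k[x_1,x_2,y_1,y_2]$ the weights $1,1,-1,-1$, and let
$R=k[x_iy_j\mid 1\le i,j\le2]$. Then $\dim R+\dim S/\fkm S=3+2>4$, and
\[
K(S/\fkm S;t,u)=1-4t^2+2(u+u^{-1})t^3-t^4 .
\]
\end{ex}

\section{Equidimensional invariant subrings}\label{sec:main}

We return to the notation of the introduction.

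\begin{thm}[Main theorem]\label{main}
Let $G$ be a connected reductive group and $V$ an equidimensional representation
of $G$. Assume that $\charac k=0$, or more generally that $H^j(G,S)=0$ for all
$j>0$. Then $S$ is a free $R$-module and $R$ is a polynomial ring.
\end{thm}

\begin{rem}
In positive characteristic, the vanishing holds when $S$ has a good filtration
\cite[Chapter~II.4]{Jan}. We do not know whether this assumption can be removed.
Note that in characteristic zero the proof reduces only the action of a maximal
torus modulo $p$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T\subset G$ be a maximal torus, and choose the variables $x_j$ to be weight
vectors for $T$. Then $R\subset S$ satisfies the assumptions of
Section~\ref{sec:char}.

Let $E_\bullet$ be the minimal graded free resolution of $k$ over $R$. The group
$G$ acts on $E_\bullet\otimes_RS$ through $S$, and the invariant subcomplex is
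$E_\bullet$. Assume that $\Tor_i^R(k,S)\ne0$ for some $i\ge1$. Let $a$ be the
least degree in which one of these modules is non-zero, and let $C_\bullet$ be
the degree $a$ part of $E_\bullet\otimes_RS$. This complex is bounded, because
$E_i$ is generated in degrees at least $i$. Take the largest $i$ with
$H_i(C_\bullet)\ne0$, so that $i\ge1$.

By Corollary~\ref{lowest}, $T$ acts trivially on $H_i(C_\bullet)$, and hence so
do its conjugates. Their union is dense in $G$, since $G$ is connected and
reductive. Thus
\begin{equation}\label{trivial}
H_i(C_\bullet)^G=H_i(C_\bullet)\ne0 .
\end{equation}

Let $B_i\subset Z_i\subset C_i$ be the boundaries and the cycles. By the choice
of $i$, the complex $\cdots\to C_{i+2}\to C_{i+1}$ is a finite resolution of
$B_i$. Its terms have no higher $G$-cohomology, so $H^1(G,B_i)=0$ by dimension
shifting. Therefore $Z_i^G\to H_i(C_\bullet)^G$ is surjective. But an element of
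$Z_i^G$ is a cycle of $E_\bullet$, and so it is a boundary. This contradicts
\eqref{trivial}.

We conclude that $\Tor_1^R(k,S)=0$. By the graded version of Nakayama's lemma,
$S$ is free over $R$. Regularity descends along faithfully flat maps, so the
graded ring $R$ is regular, and it is a polynomial ring.
\end{proof}

For the rest of this section, let $\charac k=0$. In the setting of
Theorem~\ref{HN}, the modules of covariants are maximal Cohen--Macaulay, and only
finitely many indecomposable modules occur in them. The next corollary shows
that either property forces $R$ to be the invariant subring of a finite group.

\begin{cor}\label{disconnected}
For a reductive group $G$ with identity component $G^\circ$, the following
conditions are equivalent.
\begin{enumerate}
\item $V$ is equidimensional.
\item Every non-zero module of covariants is maximal Cohen--Macaulay.
\item $V$ is cofree as a representation of $G^\circ$.
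\item Up to isomorphism and degree shift, only finitely many indecomposable
      graded $R$-modules are direct summands of modules of covariants.
\end{enumerate}
If they hold, then $R$ is the invariant subring of a linear action of the finite
group $G/G^\circ$ on a polynomial ring.
\end{cor}

\begin{proof}
We have $S\cong\bigoplus_WM(W)\otimes_kW^*$, where $W$ runs over the irreducible
representations. Both (1) and (2) say that a homogeneous system of parameters of
$R$ is a regular sequence on $S$; this equivalence is well known. Put
$R^\circ=S^{G^\circ}$. It is finite over $R$, so $V$ is equidimensional for $G$
if and only if it is so for $G^\circ$. Hence (1) and (3) are equivalent by
Theorem~\ref{main}.

If (3) holds, then each $M(W)$ is a direct summand of a finite sum of shifts of
$R^\circ$, and (4) follows from the Krull--Schmidt theorem. Assume (4). Each of
the finitely many modules $M$ in question is torsion-free, and so contains a
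shift of $R$. Thus there is $\varepsilon>0$ such that all of them satisfy
\[
H(M;t)\ge\varepsilon\,H(M/\fkm M;t)\,H(R;t)\qquad(1/2\le t<1).
\]
This inequality is preserved by shifts and direct sums, so it holds for $S$.
Comparing the poles at $t=1$ gives $n\ge\dim S/\fkm S+d$. The opposite
inequality always holds, and we obtain (1).

For the last assertion, let $\fkm^\circ=R^\circ_{>0}$. The polynomial ring
$R^\circ$ is the symmetric algebra of a $G/G^\circ$-stable graded complement of
$(\fkm^\circ)^2$ in $\fkm^\circ$.
\end{proof}

A representation is called visible if its null cone $\Spec S/\fkm S$ consists of
finitely many orbits \cite{Kac}.

\begin{cor}
Every visible representation of a connected reductive group is cofree.
\end{cor}

\begin{proof}
The dimension of the null cone is that of some orbit. This is at most the
dimension of a general orbit, which is at most $n-d$. So Theorem~\ref{main}
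applies.
\end{proof}

There is also a version for non-linear actions.

\begin{cor}
Let a reductive group $G$ act on a smooth affine variety $Z$, and assume that
all fibers of the quotient map $\pi:Z\to X=\Spec k[Z]^G$ have the same
dimension. Then $X$ has only finite quotient singularities. If the closed orbit
over $x\in X$ has connected stabilizers, then $X$ is smooth at $x$ and $\pi$ is
flat over $x$.
\end{cor}

\begin{proof}
Let $H$ be the stabilizer of a point of the closed orbit over $x$, and let $N$
be the normal space to the orbit at that point. By Luna's slice theorem
\cite{Lun}, $H$ is reductive, $(X,x)$ is \'etale locally isomorphic to
$\Spec k[N]^H$ at the origin, and $\pi^{-1}(x)$ is a bundle over $G/H$ whose
fiber is the null cone of $N$. Since $\dim Z=\dim G/H+\dim N$, the
representation $N$ is equidimensional. Now apply Corollary~\ref{disconnected}
and Theorem~\ref{main}. An equidimensional morphism between smooth varieties is
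flat.
\end{proof}

\section{$F$-signature of the base of an equidimensional morphism}
\label{sec:proj}

In this section, we replace characters by Chern characters. Let $(R,\fkm)$ now
be the local ring of a $d$-dimensional variety at a closed point, where $d\ge1$.
If $\charac k=p>0$, the Hilbert--Kunz multiplicity of an ideal $J$ of finite
colength is $\eHK(J)=\lim_{q\to\infty}\ell(R/J^{[q]})/q^d$ \cite{Mon}. We use the
following known properties of the $F$-signature.
\begin{enumerate}
\item[(a)] $s(R)$ is the infimum of $\eHK(J)-\eHK(J')$ over the ideals
  $J\subset J'$ of finite colength with $\ell(J'/J)=1$ \cite[Theorem~A]{PT}.
\item[(b)] If $R$ is a direct summand of a regular module-finite extension, then
  $R$ is strongly $F$-regular \cite{HH}, and hence $s(R)>0$ \cite{AL}.
\item[(c)] $s(R)\le1$, and a strongly $F$-regular ring with $s(R)=1$ is regular
  \cite[Corollary~16]{HL}.
\end{enumerate}
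The role of the group order in the formula $s(R)=1/|G|$ will be played by the
following number, which is one of the indices studied in \cite{ELW}.

\begin{dfn}
Let $\pi:Z\to X$ be a surjective projective morphism of varieties with generic
fiber $Z_\eta$. For a coherent sheaf $\calE$ on $Z$, put
\[
\chi_\eta(\calE)=\sum_i(-1)^i\dim_{k(X)}H^i(Z_\eta,\calE|_{Z_\eta}).
\]
We denote by $\delta(\pi)$ the greatest common divisor of all these integers.
\end{dfn}

This is a positive integer which depends only on $Z_\eta$. It divides
$\chi_\eta(\calO_Z)$ and the degree of every closed point of $Z_\eta$.

\begin{thm}\label{integral}
Let $\charac k=p>0$, and let $\pi:Z\to X$ be a surjective morphism of projective
varieties, where $Z$ is smooth of dimension $n$ and $\dim X=d$. Let $x\in X$ be
a closed point with $\dim\pi^{-1}(x)=n-d$, and put $R=\calO_{X,x}$. Then for
every $\fkm$-primary ideal $J$ and every vector bundle $\calE$ on $Z$,
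\begin{equation}\label{chi}
\chi(Z,\calE/J\calE)=\eHK(J)\cdot\chi_\eta(\calE).
\end{equation}
In particular, $\delta(\pi)\,\eHK(J)$ and $\delta(\pi)\,s(R)$ are integers.
\end{thm}

\begin{rem}
For $n=d$, the equality \eqref{chi} is the formula of Watanabe and Yoshida for a
regular finite extension \cite{WY1}. The use of the Frobenius map to isolate the
top Chern character, in (iii) below, is standard; see \cite{Rob}.
\end{rem}

Put $f=n-d$ and $\calO_J=\calO_Z/J\calO_Z$. The latter is a coherent sheaf on
$Z$ supported on $\pi^{-1}(x)$. We need the following analogue of
Proposition~\ref{key}.

\begin{lem}\label{chern}
For every very ample line bundle $\calL$ on $Z$, there is an integer $N$,
independent of $J$, such that
\[
\int_Z\ch(\calO_J)\exp\bigl(t\,c_1(\calL)\bigr)=N\,\eHK(J)\,\frac{t^f}{f!}
\]
as polynomials in $t$.
\end{lem}

\begin{proof}
Put $Z_R=Z\times_X\Spec R$ and $A=\bigoplus_{m\ge0}H^0(Z_R,\calL^m)$. Choose
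sections $y_0,\dots,y_f$ of $\calL$ with no common zero on $\pi^{-1}(x)$. They
define a morphism $Z_R\to\PP^f_R$. It is finite because $\calL$ is ample, and
surjective because $\dim Z_\eta=f$. So $A$ is a domain which is module-finite
over the polynomial subring $P=R[y_0,\dots,y_f]$. Let $N$ be its rank. It is
enough to prove the equality for each sufficiently large integer $t$. For a
finitely generated graded $P$-module $B$, put
\[
\ell_q(B)=\ell_R(B_{tq}/J^{[q]}B_{tq}).
\]

(i) We show that $\lim_q\ell_q(A)/q^n=N\eHK(J)t^f/f!$. For any $a\in\ZZ$ and
large $q$ we have $\ell_q(P(a))=\binom{tq+a+f}{f}\ell(R/J^{[q]})$. So the claim
holds with a graded free module of rank $N$ in place of $A$.

Let $c\in P$ be non-zero and homogeneous, with leading term $c_0w$ for some
monomial order, where $0\ne c_0\in R$. Filter $(P/cP)_{tq+a}$ by the monomials
in this order. The $O(q^f)$ monomials divisible by $w$ give factors which are
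quotients of $R/c_0R$. The other $O(q^{f-1})$ monomials give quotients of $R$.
Since $\ell(R/(c_0R+J^{[q]}))=O(q^{d-1})$, we get
$\ell_q((P/cP)(a))=O(q^{n-1})$. Hence $\ell_q(B)=O(q^{n-1})$ whenever $cB=0$.

Now choose a graded free submodule $E\subset A$ of rank $N$ and a homogeneous
$c\ne0$ with $cA\subset E$. The cokernels of $E\to A$ and of $c:A\to E(\deg c)$
are killed by $c$. Therefore
\[
\ell_q(E(\deg c))-O(q^{n-1})\le\ell_q(A)\le\ell_q(E)+O(q^{n-1}),
\]
which proves the claim.

(ii) Let $F$ be the absolute Frobenius morphism of $Z$, and put
$\calG=\calO_J\otimes\calL^t$. We show that, if $t$ is large, then
$\chi(Z,F^{e*}\calG)=\ell_q(A)$ for all $e$. Take an exact sequence
\[
\calE_{f+2}\to\cdots\to\calE_2\to\calO^{\oplus\mu}\to\calO\to\calO_J\to0
\]
on $Z_R$, in which $\calO^{\oplus\mu}\to\calO$ is given by generators of $J$ and
$\calE_i$ is a finite sum of copies of $\calL^{-a_i}$ with $a_i\ge0$. Choose
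$m_0\ge1$ such that $\calL^m$ has no higher cohomology on $Z_R$ for $m\ge m_0$,
and let $t\ge m_0+\max_ia_i$. Tensor the sequence with $\calL^t$ and apply
$F^{e*}$. It stays exact since $Z_R$ is regular \cite{Kun}, and none of its
locally free terms has higher cohomology. The cohomology of coherent sheaves on
$Z_R$ vanishes above degree $f$. By dimension shifting, $F^{e*}\calG$ and its
first two syzygy sheaves have no higher cohomology. Thus
$H^0(F^{e*}\calG)=A_{tq}/J^{[q]}A_{tq}$, and the claim follows.

(iii) By a finite locally free resolution and the splitting principle,
$\ch_j(F^{e*}\calG)=q^j\ch_j(\calG)$. The Hirzebruch--Riemann--Roch theorem
\cite[Corollary~15.2.1]{Ful} then gives
\[
\lim_{e\to\infty}\frac{\chi(Z,F^{e*}\calG)}{q^n}=\int_Z\ch(\calG)
=\int_Z\ch(\calO_J)\exp\bigl(t\,c_1(\calL)\bigr).
\]
Together with (i) and (ii), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{integral}]
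We begin with a parameter ideal $Q\subset R$, for which $\eHK(Q)$ is the
Hilbert--Samuel multiplicity $e(Q)$. The fiber over $x$ has codimension $d$ in
the smooth variety $Z$, so the Koszul complex of $Q$ on $\calE$ resolves
$\calE/Q\calE$ over $Z_R$. By Serre's theorem \cite[Chapter~IV]{Ser}, the Koszul
complex of $Q$ on a finitely generated $R$-module $M$ has Euler characteristic
$e(Q)\rank_RM$. Applying this to the modules $H^i(Z_R,\calE)$, we obtain
\eqref{chi} for $Q$.

For an arbitrary $J$, consider the class
\[
\zeta=\frac{\ch(\calO_J)}{\eHK(J)}-\frac{\ch(\calO_Q)}{\eHK(Q)}
\]
in the Chow ring of $Z$ with real coefficients. By Riemann--Roch, we have to
show that $\int_Z\zeta\,\ch(\calE)\td(T_Z)=0$.

Let $\rho:Z'\to Z$ be a tower of projective bundles on which $\calE$ and $T_Z$
have filtrations with line bundles as factors. The morphism $\pi\rho$ also
satisfies the assumptions of the theorem, and
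$\rho^*\calO_J=\calO_{Z'}/J\calO_{Z'}$. So Lemma~\ref{chern} gives
\[
\int_{Z'}\rho^*\zeta\cdot c_1(\calL)^j=0
\]
for all $j\ge0$ and all very ample $\calL$ on $Z'$. Let $\calL_0$ be very ample
and let $\calL_1,\dots,\calL_j$ be any line bundles on $Z'$. For
$\calL=\bigotimes_i\calL_i^{a_i}$, the integral is a polynomial in
$a_0,\dots,a_j$. It vanishes whenever $a_0$ is large enough compared with the
other $a_i$, so it is zero. Hence $\rho^*\zeta$ pairs to zero with every
polynomial in first Chern classes of line bundles.

The class $\rho^*(\ch(\calE)\td(T_Z))$ is such a polynomial. There is also a
product $h$ of first Chern classes of tautological line bundles with
$\rho_*h=[Z]$. The projection formula gives
\[
\int_Z\zeta\,\ch(\calE)\td(T_Z)
=\int_{Z'}\rho^*\zeta\cdot\rho^*(\ch(\calE)\td(T_Z))\cdot h=0,
\]
and \eqref{chi} is proved.

Every coherent sheaf on $Z$ has a finite resolution by vector bundles. So
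$\delta(\pi)=\chi_\eta(\calE)-\chi_\eta(\calE')$ for some vector bundles $\calE$
and $\calE'$, and $\delta(\pi)\eHK(J)\in\ZZ$ by \eqref{chi}. By (a),
$\delta(\pi)s(R)$ is the infimum of a set of non-negative integers, so it is an
integer.
\end{proof}

Since the $F$-signature detects regularity, we obtain a criterion for smoothness
in characteristic zero.

\begin{thm}\label{smooth}
Let $\charac k=0$, and let $\pi:Z\to X$ be a surjective projective morphism from
a smooth variety to a normal variety with $\delta(\pi)=1$. If $x\in X$ is a
closed point with $\dim\pi^{-1}(x)=\dim Z-\dim X$, then $X$ is smooth at $x$ and
$\pi$ is flat over a neighborhood of $x$.
\end{thm}

\begin{proof}
We may assume that $d=\dim X\ge1$. Replace $X$ by an affine neighborhood of $x$,
take projective closures, and resolve the singularities which appear over the
boundary. This changes neither the generic fiber nor the morphism near $x$. So
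we may assume that $Z$ and $X$ are projective, $Z$ is smooth, and $X$ is normal
near $x$. Choose vector bundles $\calE$ and $\calE'$ on $Z$ with
$\chi_\eta(\calE)-\chi_\eta(\calE')=1$.

Let $W\subset Z$ be the intersection of $\dim Z-d$ general hyperplane sections.
It is a smooth variety of dimension $d$ which meets $\pi^{-1}(x)$ in a non-empty
finite set. Hence $W_U=W\cap\pi^{-1}(U)$ is finite and surjective over some
normal affine neighborhood $U$ of $x$. The trace divided by the degree splits
the inclusion $k[U]\subset k[W_U]$.

Spread out all these data, including the splitting, over a finitely generated
subring of $k$. Consider the geometric fiber over a general closed point. By
generic flatness and constructibility, it satisfies the assumptions of
Theorem~\ref{integral}, the variety $W_U$ stays smooth, and the numbers $d$,
$\chi_\eta(\calE)$, $\chi_\eta(\calE')$ and the embedding dimension of $X$ at
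$x$ are unchanged. Let $R$ be the local ring at $x$ of this reduction of $X$.
Then $s(R)$ is an integer by Theorem~\ref{integral}, and it is positive by (b).
By (c), $R$ is regular. So the embedding dimension of $X$ at $x$ is $d$, and $X$
is smooth at $x$. Over a neighborhood of $x$, the morphism $\pi$ is an
equidimensional morphism between smooth varieties, and therefore it is flat.
\end{proof}

\begin{cor}\label{mori}
Let $\charac k=0$, and let $\pi:Z\to X$ be a surjective projective morphism from
a smooth variety to a normal variety, all of whose fibers have the same
dimension. If a general fiber $Y$ satisfies $\chi(Y,\calO_Y)=\pm1$, then $X$ is
smooth and $\pi$ is flat. This applies when $Y$ is rationally connected, and in
particular when $\pi$ has connected fibers and $-K_Z$ is $\pi$-ample.
\end{cor}

\begin{proof}
The number $\delta(\pi)$ divides $\chi_\eta(\calO_Z)=\chi(Y,\calO_Y)$. If $Y$ is
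rationally connected or Fano, then $H^i(Y,\calO_Y)=0$ for $i>0$.
\end{proof}

\begin{rem}
For Mori contractions, the smoothness of the base was known in special
situations, such as conic bundles \cite{And}, scrolls \cite{Fuj}, and
contractions of maximal length \cite{HoN}. See \cite{AW} for a survey of
contractions of smooth varieties.
\end{rem}

The last example shows that the connectedness of $G$ in Theorem~\ref{main} and
the condition $\delta(\pi)=1$ in Theorem~\ref{smooth} are both needed.

\begin{ex}
Let $\charac k=0$, and let $\Gamma=\{\pm1\}$ act on $k^2$ by scalars. This
representation is equidimensional, but $X=k^2/\Gamma$ is singular. Let $\Gamma$
also act on an elliptic curve $Y$ by translation by a point of order $2$. Then
$Z=(Y\times k^2)/\Gamma$ is smooth, and $\pi:Z\to X$ is projective with
one-dimensional fibers. The image of $\{0\}\times k^2$ has degree $2$ over $X$,
so $\delta(\pi)=2$ by Theorem~\ref{smooth}. In odd characteristic, the reduction
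of $X$ has $F$-signature $1/2=1/\delta(\pi)$ at the origin.
\end{ex}

\end{document}
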